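\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\po}{\partial\Omega}
\newcommand{\Wo}{\mathring W^{m,2}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}

\title{Ordered products of capacities and an exact\\ Wiener test of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In an arbitrary domain of $\RR^n$, $2\le n\le 2m+1$, solutions of the Dirichlet problem for $(-\Delta)^m$ have bounded derivatives of order $\lambda=\lfloor m-n/2+1/2\rfloor$. For the continuity of these derivatives at a boundary point, Mayboroda and Maz'ya found one capacitary condition that is sufficient and another that is necessary.

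We close the gap between the two for all such $m$ and $n$, and in particular for the gradient of a biharmonic function in $\RR^3$. We obtain:\\
(1) a single necessary and sufficient condition, namely the vanishing of an ordered product of matrices formed from the capacities;\\
(2) the leading asymptotic term of every solution at an arbitrary boundary point;\\
(3) examples showing that the known necessary condition is not sufficient, and that regularity depends on the order in which the capacities occur.
\end{abstract}

\section{Introduction}

Whether harmonic functions attain their Dirichlet data at a given boundary point is decided by Wiener's criterion \cite{W}: one measures the capacity of the complement in shrinking annuli and asks whether a series of these numbers diverges. Maz'ya \cite{M} extended the criterion to the continuity of solutions of some higher order equations, among them the polyharmonic equation of order $2m$ in dimensions $2m$, $2m+1$ and $2m+2$. Li \cite{Li} has recently shown that it fails for $m\ge3$, $n\ge 2m+3$ and for $m=2$, $n\ge9$. In dimensions $n<2m$ solutions are continuous by the Sobolev embedding, and the question concerns their derivatives.

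Let $m\ge1$, $2\le n\le 2m+1$, let $\Omega\subset\RR^n$ be a bounded open set whose boundary contains the origin $O$, and consider the problem
\begin{equation}\label{bvp}
(-\Delta)^m u=f\ \text{ in }\Omega,\qquad f\in C_0^\infty(\Omega),\qquad u\in\Wo(\Omega).
\end{equation}
Here $\Wo(\Omega)$ is the completion of $C_0^\infty(\Omega)$ in the norm $\|\nabla^m u\|_{L^2}$. Put $\sigma=1$ for odd $n$, $\sigma=0$ for even $n$, and
\[
\lambda=m-\frac{n-\sigma}{2}.
\]
Mayboroda and Maz'ya proved that $\nabla^\lambda u$ is always bounded, first for $m=2$, $n=3$ \cite{MM1} and then in general \cite{MM2}. The point $O$ is called \emph{$\lambda$-regular} if $\nabla^\lambda u(x)\to0$ as $x\to O$, $x\in\Omega$, for every solution of \eqref{bvp}.

To describe what is known about $\lambda$-regularity, let $Z=\{0,1,\dots,\lambda\}$ for odd $n$ and $Z=\{k:0\le k\le\lambda,\ \lambda-k\text{ even}\}$ for even $n$. Let $\Pi$ be the span of the spherical harmonics with degrees in $Z$, and write $C_{r,R}=\{r<|x|<R\}$. For $P\in\Pi$ the capacity ${\rm Cap}_P(\overline{C_{2^{-i},2^{-i+2}}}\setminus\Omega)$ is the infimum of $\int|\nabla^m u|^2dx$ over those $u\in\Wo(C_{2^{-i-2},2^{-i+4}})$ which equal $P(x/|x|)$ near the indicated set. We abbreviate
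\[
c_i(P)=i^{\,1-\sigma}\,2^{-i(2m-n)}\,{\rm Cap}_P(\overline{C_{2^{-i},2^{-i+2}}}\setminus\Omega),\qquad i\ge1 .
\]
The main theorem of \cite{MM3}, which extends the biharmonic result \cite[Theorem 1.2]{MM1}, says that
\begin{equation}\label{suff}
\sum_i\ \inf_{\|P\|=1}c_i(P)=\infty
\end{equation}
is sufficient for $\lambda$-regularity, and that
\begin{equation}\label{nec}
\inf_{\|P\|=1}\ \sum_i c_i(P)=\infty
\end{equation}
is necessary. The two agree when $\lambda=0$, because $\Pi$ is then one-dimensional. For $\lambda\ge1$ they differ, and an example in \cite[\S9]{MM1} shows that \eqref{suff} need not be necessary. We are not aware of an earlier characterization of $\lambda$-regularity in any case with $\lambda\ge1$.

Our criterion uses a specific scalar product on $\Pi$. Set
\begin{equation}\label{beta}
\beta_{k,l}=(k+2l-\lambda)(k+2l-\lambda+\sigma),\qquad k\ge0,\quad l=0,\dots,m-1 .
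\end{equation}
These are nonnegative integers. For $k\in Z$ exactly one of them is zero, and for $k\notin Z$ none is. For $k\in Z$ let $a_k$ be the product of the nonzero ones, and define
\begin{equation}\label{scal}
\langle P,R\rangle=\sum_{k\in Z}a_k\int_{S^{n-1}}P^{[k]}R^{[k]}\,d\omega,\qquad \|P\|^2=\langle P,P\rangle,
\end{equation}
where $P^{[k]}$ is the component of $P$ of degree $k$. Next, let
\[
r_j=2^{-j}\ \ (n\text{ odd}),\qquad r_j=2^{-2^j}\ \ (n\text{ even}),\qquad K_j=\overline{C_{r_{j+1},r_{j-1}}}\setminus\Omega,
\]
and for $j\ge1$ put
\begin{equation}\label{gamma}
\gamma_j(P)=2^j\inf\Big\{\int|\nabla^m u|^2dx:\ u\in C_0^\infty(C_{r_{j+2},r_{j-2}}),\ u=|x|^\lambda P\big(\tfrac{x}{|x|}\big)\text{ near }K_j\Big\}.
\end{equation}
This is a nonnegative quadratic form, so $\gamma_j(P)=\langle Q_jP,P\rangle$ for a symmetric operator $Q_j\ge0$ on $\Pi$. Its dual form is
$\gamma_j^*(R)=\sup\{\langle R,P\rangle^2:\gamma_j(P)\le1\}\in[0,\infty]$.
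Finally, let $T_0=I$ and
\begin{equation}\label{T}
T_j=(I+Q_j)^{-1}(I+Q_{j-1})^{-1}\cdots(I+Q_1)^{-1}.
\end{equation}

\begin{theorem}\label{t1}
Let $2\le n\le2m+1$, let $\Omega\subset\RR^n$ be a bounded open set, and let $O\in\po$. The following are equivalent:
\begin{enumerate}
\item[\rm(i)] the point $O$ is $\lambda$-regular;
\item[\rm(ii)] $T_j\to0$ as $j\to\infty$;
\item[\rm(iii)] for every sequence $(P_j)_{j\ge0}$ in $\Pi$ that does not tend to zero,
\[
\sum_{j=1}^\infty\big(\gamma_j(P_j)+\gamma_j^*(P_j-P_{j-1})\big)=\infty .
\]
\end{enumerate}
The equivalence persists if the $\gamma_j$ are replaced by any quadratic forms comparable to them uniformly in $j$.
\end{theorem}

For odd $n$ one has $\gamma_j\approx c_{j+1}$, so the capacities of \cite{MM1,MM3} can be used as they stand. Take, in particular, $m=2$ and $n=3$. Then $P=b_0+b_1\omega_1+b_2\omega_2+b_3\omega_3$, $a_0=2$, $a_1=6$ and $\|P\|^2=8\pi(b_0^2+\dots+b_3^2)$. If $M_j$ is the symmetric $4\times4$ matrix of the form $b\mapsto 2^{-j}{\rm Cap}_P(\overline{C_{2^{-j},2^{-j+2}}}\setminus\Omega)$, the theorem reads
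\[
O\text{ is $1$-regular}\quad\Longleftrightarrow\quad \lim_{j\to\infty}(I+M_j)^{-1}\cdots(I+M_1)^{-1}=0 .
\]

When $\dim\Pi=1$, condition (ii) is the divergence of a Wiener series. In general, the sufficiency of \eqref{suff} follows by estimating the norm of the product by the product of the norms, and the necessity of \eqref{nec} follows by taking constant sequences in (iii); see \S7.

The products $T_j$ also describe the solutions when $O$ is irregular.

\begin{theorem}\label{t2}
Under the assumptions of Theorem~\ref{t1}, for every solution of \eqref{bvp} there is $P\in\Pi$ such that
\begin{equation}\label{asym}
\lim_{j\to\infty}\ \sup_{r_{j+1}\le r\le r_j}\big\|r^{-\lambda}u(r\,\cdot)-T_jP\big\|_{L^2(S^{n-1})}=0 .
\end{equation}
For $n<2m$ this holds in the uniform norm. Moreover,
\begin{equation}\label{limsup}
\limsup_{\Omega\ni x\to O}|\nabla^\lambda u(x)|\approx\lim_{j\to\infty}\|T_jP\|,
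\end{equation}
with constants depending only on $m$ and $n$. Conversely, for every $P\in\Pi$ there is $f\in C_0^\infty(\Omega)$ for which the solution satisfies \eqref{asym}.
\end{theorem}

A rate of decay at regular points is given in Proposition~\ref{p:rate}. The next result shows that neither of the earlier conditions is a criterion once $\lambda\ge1$. It also explains why an ordered product appears in place of a series.

\begin{theorem}\label{t3}
Let $2\le n<2m$. There are bounded domains $\Omega'$ and $\Omega''$, both satisfying \eqref{nec} and both violating \eqref{suff}, such that $O$ is $\lambda$-irregular for $\Omega'$ and $\lambda$-regular for $\Omega''$. For odd $n$, the sequence $(\gamma_j)$ of $\Omega''$ is a rearrangement of that of $\Omega'$.
\end{theorem}

Several ingredients of the proofs come from earlier work. The space $\Pi$, the positivity of $(-\Delta)^m$ with the weights $|x|^{-1}$ and $\log|x|^{-1}$, and the local bounds of \S3 are due to Mayboroda and Maz'ya \cite{MM1,MM2,MM3}. We include short proofs, since we need the estimates in a different form. The capacity ${\rm Cap}_P$ goes back to Maz'ya and Tashchiyan \cite{MT}. The iteration in \S5 and the gluing of capacitary potentials in \S6 are modelled on \cite[\S\S7--8]{MM1}. A dynamical system for the low spherical harmonics was used by Maz'ya and McOwen \cite{MMc} to study second order equations with rough coefficients. Lemma~\ref{l:disc} is akin to perturbation arguments for the system $\dot x=-A(t)x$, $A\ge0$, in adaptive control \cite{A,MN}. What is new here is the comparison, in both directions, between the boundary value problem and the recursion $P_j-P_{j-1}=-Q_jP_j$, with errors measured by the dual forms $\gamma_j^*$.

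\section{Weighted form and global estimate}

We first fix the notation. All functions are real, and elements of $\Wo(\Omega)$ are extended by zero. The gradient $\nabla^m$ is normalized so that $\int|\nabla^mu|^2dx=\int u(-\Delta)^mu\,dx$ on $C_0^\infty$. Positive constants $c$, $C$, and those implicit in $\approx$, depend only on $m$ and $n$ unless otherwise stated. We write $B_r=B_r(O)$, $S=S^{n-1}$ and $\|\cdot\|_S=\|\cdot\|_{L^2(S)}$.

The coordinates $t=\log|x|^{-1}$, $\omega=x/|x|$ identify $\RR^n\setminus\{O\}$ with the cylinder $\RR\times S$. A prime denotes $\partial_t$. With a function $u$ we always associate
\[
v(t,\omega)=e^{\lambda t}u(x).
\]
Let $v_k(t)$ be the component of $v(t,\cdot)$ of degree $k$, and let $\bar v(t)=\sum_{k\in Z}v_k(t)\in\Pi$. For a spherical harmonic $Y$ of degree $k$ we have $-\Delta(r^sY)=(k-s)(k+s+n-2)r^{s-2}Y$. Iterate this with $s=\lambda-z$ and list the second factors in reverse order. The result is $(-\Delta)^mu=e^{(2m-\lambda)t}Lv$, where $(Lv)_k=L_k(\partial_t)v_k$ and
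\begin{equation}\label{L}
L_k(z)=\prod_{l=0}^{m-1}(k+2l-\lambda+z)(k+2l-\lambda+\sigma-z)=\prod_{l=0}^{m-1}(\beta_{k,l}+\sigma z-z^2).
\end{equation}
Every nonzero $\beta_{k,l}$ is comparable to $(1+k)^2$.

Let $\rho(t)=1$ for odd $n$ and $\rho(t)=t$ for even $n$. Put $t_j=\log r_j^{-1}$ for $j\ge-1$ and $I_j=[t_{j-2},t_{j+2}]$ for $j\ge1$. Then $\rho\ge c$ on $[t_{-1},\infty)$, and the radii were chosen so that in both parities
\begin{equation}\label{grid}
\int_{t_j}^{t_{j+1}}\frac{dt}{\rho(t)}=\log2 .
\end{equation}
For $j\ge-1$ fix a smooth nonincreasing function $\theta_j(t)$, equal to $1$ near $(-\infty,t_j]$ and to $0$ near $[t_{j+1},\infty)$, with $|\theta_j^{(i)}|\le C/\rho$ on $[t_j,t_{j+1}]$ for $1\le i\le2m$. For $j\ge1$ set
\[
\chi_j=\theta_j-\theta_{j-1},\qquad \zeta_j=\theta_{j+1}-\theta_{j-2}.
\]
Thus $\chi_j$ is supported in $(t_{j-1},t_{j+1})$, while $\zeta_j$ is supported inside $I_j$ and equals $1$ near $[t_{j-1},t_{j+1}]$.

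For $v\in W^{m,2}_{\rm loc}(\RR\times S)$ define
\[
e(v)=\sum_{k\ge0}\sum_{i=i_k}^m(1+k)^{2(m-i)}\|\partial_t^iv_k\|_S^2,\qquad
E_j(v)=\int_{I_j}\rho\,e(v)\,dt,\qquad E(v)=\int_{t_{-1}}^\infty\rho\,e(v)\,dt,
\]
where $i_k=1$ for $k\in Z$ and $i_k=0$ otherwise. The integral of $e(v)+\|\bar v\|^2$ over an interval $I$ is comparable to $\|v\|^2_{W^{m,2}(I\times S)}$. Note that $e(v-P)=e(v)$ for $P\in\Pi$ and that $\sum_jE_j(v)\le4E(v)$.

\begin{lemma}\label{l:elem}
Let $v\in W^{m,2}_{\rm loc}(\RR\times S)$ and $j\ge1$. Then
\begin{equation}\label{osc}
\int_{I_j}\|\bar v'\|\,dt+\sup_{s,t\in I_j}\|v(t)-\bar v(s)\|_S\le CE_j(v)^{1/2},
\end{equation}
and for $n<2m$ the norm $\|\cdot\|_S$ may be replaced by the uniform norm. If $\eta$ is any of the functions $\theta_l$, $1-\theta_l$, $\chi_l$, $\zeta_l$, then
\begin{equation}\label{cut}
E_j(\eta v)\le C\Big(E_j(v)+\min_{I_j}\|\bar v\|^2\Big),\qquad
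E(\eta v)\le C\Big(E(v)+\sup\|\bar v\|^2\Big).
\end{equation}
Finally,
\begin{align}
\int|\nabla^mu|^2dx&\le C\big(E(v)+\sup\|\bar v\|^2\big)&&\text{if $v$ has compact support in $\{t\ge t_{-1}\}$},\label{dir1}\\
2^j\int|\nabla^mu|^2dx&\approx E(v)&&\text{if $v$ is supported in $I_j\times S$}.\label{dir2}
\end{align}
\end{lemma}

\begin{proof}
The bound for $\int\|\bar v'\|$ follows from the Cauchy--Schwarz inequality and \eqref{grid}. Since $\|v-\bar v\|^2_{W^{m,2}(I_j\times S)}\le CE_j(v)$, the trace and embedding theorems on strips of unit length give the rest of \eqref{osc}. By Leibniz' rule, $e(\eta v)\le Ce(v)+C\rho^{-2}\|\bar v\|^2\,\mathbf 1_{{\rm supp}\,\eta'}$. With \eqref{grid} and \eqref{osc} this yields \eqref{cut}.

Put $w=e^{-\sigma t/2}v$. By \eqref{L} and Plancherel's theorem in $t$,
\[
\int|\nabla^mu|^2dx=\iint e^{-\sigma t}\,v\,Lv\,d\omega\,dt=\sum_k\int_\RR\prod_l\Big(\beta_{k,l}+\frac\sigma4+\xi^2\Big)\|\widehat w_k(\xi)\|_S^2\,d\xi .
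\]
This is comparable to $\int e^{-t}(e(v)+\|\bar v\|^2)\,dt$ for odd $n$ and to $\int e(v)\,dt$ for even $n$. Now \eqref{dir1} is clear, and \eqref{dir2} follows with the help of \eqref{osc}.
\end{proof}

For $v\in W^{m,2}_{\rm loc}$ and $\psi\in W^{m,2}$ with compact support in $\{t\ge t_{-1}\}$, set
\[
\cB(v,\psi)=\int_\RR\int_S Lv\cdot\rho\,\psi\,d\omega\,dt,
\]
understood as a duality pairing. In the variable $x$ this is the form of $(-\Delta)^m$ with the weight $|x|^{-1}$ or $\log|x|^{-1}$. The next lemma isolates the one term of $\cB$ that the energy does not control. This term is the origin of the scalar product \eqref{scal}. Inequality \eqref{coer} is the weighted positivity of \cite{MM2}; see also \cite[\S2]{MM3}.

\begin{lemma}\label{l:form}
For $v$ and $\psi$ as above,
\begin{gather}
\Big|\cB(v,\psi)-\int\langle\bar v',\bar\psi\rangle\,dt\Big|\le C\int\rho\,e(v)^{1/2}e(\psi)^{1/2}dt,\label{main}\\
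\cB(\psi,\psi)\ge cE(\psi).\label{coer}
\end{gather}
If one of the functions $v$, $\psi$ is supported in $I_j\times S$, then
\begin{equation}\label{loc}
|\cB(v,\psi)|\le CE_j(v)^{1/2}E_j(\psi)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $v$ and $\psi$ smooth. Write $L_k(z)=\sum_{i=0}^{2m}d_{k,i}z^i$, so that $|d_{k,i}|\le C(1+k)^{2m-i}$. After $q=\lfloor i/2\rfloor$ integrations by parts, the contribution of $d_{k,i}z^i$ to $\cB(v,\psi)$ is
\begin{equation}\label{term}
(-1)^qd_{k,i}\iint\partial_t^{i-q}v_k\,\big(\rho\,\partial_t^q\psi_k+q\rho'\,\partial_t^{q-1}\psi_k\big)\,d\omega\,dt .
\end{equation}
The sum of these products is bounded by the right-hand side of \eqref{main}, once we omit those with $k\in Z$ in which $v_k$ or $\psi_k$ is not differentiated. Let $k\in Z$; then $d_{k,0}=0$. For odd $n$ we have $\rho'=0$, and the only omitted product comes from $i=1$, where $d_{k,1}=a_k$. For even $n$ only even $i$ occur, and the only omitted product comes from $i=2$, where $d_{k,2}=-a_k$ and $\rho'=1$. In both cases it equals $a_k\iint v_k'\psi_k$. This proves \eqref{main}.

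Inequality \eqref{loc} follows from \eqref{main}, \eqref{osc} and $\int\langle\bar v',\bar\psi\rangle=-\int\langle\bar v,\bar\psi'\rangle$.

We turn to \eqref{coer}. Let $n$ be even. For $v=\psi$ and $i=2q$, the part of \eqref{term} containing $\rho'$ integrates to zero. The number $(-1)^qd_{k,2q}$ is the elementary symmetric function of degree $m-q$ of the $\beta_{k,l}$. It is comparable to $(1+k)^{2(m-q)}$, except that it vanishes when $q=0$ and $k\in Z$. Hence $\cB(\psi,\psi)\approx E(\psi)$.

Let $n$ be odd. Then $\cB(\psi,\psi)=\sum_k\int{\rm Re}\,L_k(\ii\xi)\,\|\widehat\psi_k(\xi)\|_S^2\,d\xi$, and ${\rm Re}\,L_k(\ii\xi)$ is even in $\xi$. Fix $k$ and $\xi>0$. Let $b_l=k+2l-\lambda$ and $p_l=\max\{b_l,-1-b_l\}$. The $b_l$ are distinct and have the same parity, so the $p_l$ are distinct nonnegative integers. Since $\beta_{k,l}=p_l(p_l+1)$,
\[
L_k(\ii\xi)=\prod_l(p_l+\ii\xi)(p_l+1-\ii\xi).
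\]
Put $p=\min p_l$ and $q=1+\max p_l$, so that $q\le p+2m$. The function $\vartheta(s)=\arg(s+\ii\xi)\in(0,\pi/2]$ decreases on $[0,\infty)$. Therefore the argument $\Theta=\sum_l(\vartheta(p_l)-\vartheta(p_l+1))$ of $L_k(\ii\xi)$ satisfies $0\le\Theta\le\vartheta(p)-\vartheta(q)$, and
\[
\cos\Theta\ge\frac{pq+\xi^2}{\sqrt{p^2+\xi^2}\sqrt{q^2+\xi^2}}\ge\Big(\frac{p^2+\xi^2}{q^2+\xi^2}\Big)^{1/2}.
\]
If $k\notin Z$, then $p\ge1$, so ${\rm Re}\,L_k(\ii\xi)\ge c|L_k(\ii\xi)|\ge c((1+k)^2+\xi^2)^m$. If $k\in Z$, then $p=0$ and $|L_k(\ii\xi)|\ge\xi(1+\xi^2)^{m-1/2}$, so ${\rm Re}\,L_k(\ii\xi)\ge c\,\xi^2(1+\xi^2)^{m-1}$. These two bounds give \eqref{coer}.
\end{proof}

The following global estimate will be applied both to solutions and to correctors.

\begin{lemma}\label{l:glob}
Let $z\in W^{m,2}(\RR\times S)$ have compact support in $\{t\ge t_0\}$. Suppose that $|\cB(z,\theta_jz)|\le\delta E(\theta_jz)^{1/2}$ for all $j\ge1$. Then
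\[
E(z)+\sup\|\bar z\|^2\le C\delta^2 .
\]
\end{lemma}

\begin{proof}
For large $j$ we have $\theta_jz=z$, and \eqref{coer} gives $E(z)\le C\delta^2$. Let $\mu=\sup\|\bar z\|$ and choose $j\ge1$ so that the supremum is attained in $I_j$. By \eqref{cut}, $E(\theta_jz)^{1/2}\le C(\delta+\mu)$. Hence, by \eqref{main},
\[
\frac12\int|\theta_j'|\,\|\bar z\|^2dt=\int\langle\bar z',\theta_j\bar z\rangle\,dt\le C\delta(\delta+\mu).
\]
Since $\int|\theta_j'|=1$ and $\|\bar z\|\ge\mu-C\delta$ on $I_j$ by \eqref{osc}, we get $\mu^2\le C\delta(\delta+\mu)$. Thus $\mu\le C\delta$.
\end{proof}

\section{Local energy and pointwise estimates}

Let $\Omega$ be a bounded open set with $O\notin\Omega$, viewed also as a subset of the cylinder. We call $v\in W^{m,2}_{\rm loc}(\RR\times S)$ \emph{admissible} if, for each $\eta\in C_0^\infty(\RR)$, the function $\eta(t)v$ lies in the closure of $C_0^\infty(\Omega)$ in $W^{m,2}(\RR\times S)$. Admissibility is preserved by multiplication by smooth functions of $t$ and by weak limits in $W^{m,2}_{\rm loc}$. If $u\in\Wo(\Omega)$, then $v$ is admissible. For $N\ge0$, such a function $u$ is polyharmonic in $\Omega\cap B_{r_N}$ (that is, $(-\Delta)^mu=0$ there) if and only if $\cB(v,\psi)=0$ for all admissible $\psi$ with compact support in $\{t>t_N\}$.

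\begin{proposition}\label{p:local}
Let $N\ge1$ and let $u\in\Wo(\Omega)$ be polyharmonic in $\Omega\cap B_{r_N}$. Then
\begin{equation}\label{local}
\sum_{j\ge N}E_j(v)+\sup_{t\ge t_{N-2}}\|\bar v(t)\|^2\le C\Big(E_N(v)+\min_{I_N}\|\bar v\|^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
Denote the expression in parentheses by $\delta^2$. Assume first that $O\notin\overline\Omega$, so that $z=(1-\theta_{N-1})v$ has compact support. Let $\psi=\theta_jz$. Since $z=v$ near $\{t\ge t_N\}$, the equation gives $\cB(z,(1-\theta_N)\psi)=0$. The function $\theta_N\psi$ is supported in $I_N\times S$, and $\bar\psi(t_{N-1})=0$. By \eqref{loc} and \eqref{cut},
\[
|\cB(z,\psi)|=|\cB(z,\theta_N\psi)|\le CE_N(z)^{1/2}E_N(\theta_N\psi)^{1/2}\le C\delta E(\psi)^{1/2}.
\]
Lemma~\ref{l:glob} now controls $v$ on $\{t\ge t_N\}$, and \eqref{osc} controls $\bar v$ on $I_N$. This proves \eqref{local}.

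In general, let $u_\varepsilon$ be the orthogonal projection of $u$ onto $\Wo(\Omega_\varepsilon)$, where $\Omega_\varepsilon=\Omega\setminus\overline{B_\varepsilon}$. It is polyharmonic in $\Omega_\varepsilon\cap B_{r_N}$. Also, $u_\varepsilon\to u$ in $\Wo(\Omega)$ as $\varepsilon\to0$, because $O\notin\Omega$. Apply \eqref{local} to $u_\varepsilon$ and pass to the limit.
\end{proof}

If $u\in\Wo(\Omega)$ is polyharmonic in $\Omega\cap B_4$, the standard Caccioppoli inequality gives $\|u\|_{W^{m,2}(B_2)}\le C\|u\|_{L^2(B_4)}$. (One tests the equation with $\eta^{2m}u$, where $\eta$ is a cut-off, and interpolates the lower derivatives.) Since $r_{-1}\le2$, \eqref{local} with $N=1$ yields
\begin{equation}\label{start}
\sum_{j\ge1}E_j(v)+\sup_{t\ge t_{-1}}\|\bar v(t)\|^2\le C\|u\|^2_{L^2(B_4)} .
\end{equation}
From this we recover the pointwise bound of \cite{MM1,MM2}, by the argument used there.

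\begin{corollary}\label{c:point}
Let $\Omega$ be a bounded open set, $x\in\Omega$, and let $u\in\Wo(\Omega)$ be polyharmonic in $\Omega\cap B_R(x)$. Then
\[
|\nabla^\lambda u(x)|^2\le CR^{-n-2\lambda}\int_{B_R(x)}u^2\,dy .
\]
\end{corollary}

\begin{proof}
By scaling, take $R=5$. Let $d={\rm dist}(x,\po)$. For $d\ge1/4$ the claim is an interior estimate. Otherwise place the origin at a boundary point nearest to $x$, so that $B_4\subset B_5(x)$. By \eqref{start} and \eqref{osc}, $\|v(t)\|_S\le C\|u\|_{L^2(B_4)}$ for $t\ge t_{-1}$. Therefore $\int_{B_{2d}}u^2\le Cd^{\,n+2\lambda}\|u\|^2_{L^2(B_4)}$, and the interior estimate in $B_d(x)\subset B_{2d}$ completes the proof.
\end{proof}

Taking $R=|x|/2$, we see that if $j\ge1$ and $u$ is polyharmonic in $\Omega\cap B_{r_{j-1}}$, then
\begin{equation}\label{point}
|\nabla^\lambda u(x)|\le C\sup_{t\ge t_{j-1}}\|v(t)\|_S,\qquad x\in\Omega\cap B_{r_j}.
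\end{equation}

From now on $O\in\po$, and $\mathcal H$ denotes the space of $u\in\Wo(\Omega)$ that are polyharmonic in $\Omega\cap B_r$ for some $r>0$. It contains all solutions of \eqref{bvp}.

\begin{corollary}\label{c:limsup}
If $u\in\mathcal H$, then $\sum_jE_j(v)<\infty$ and
\[
\limsup_{\Omega\ni x\to O}|\nabla^\lambda u(x)|\approx\limsup_{j\to\infty}\|\bar v(t_j)\|<\infty .
\]
\end{corollary}

\begin{proof}
The finiteness assertions follow from \eqref{local}. By \eqref{osc}, $\limsup_{t\to\infty}\|v(t)\|_S$ is comparable to $\limsup_j\|\bar v(t_j)\|$, so \eqref{point} gives the upper bound for $\nabla^\lambda u$.

For the lower bound let $r$ be small and $\ell=\sup_{\Omega\cap B_r}|\nabla^\lambda u|$. Since $\nabla^\lambda u=0$ a.e.\ outside $\Omega$, we have $|\nabla^\lambda u|\le\ell$ a.e.\ in $B_r$. Thus $|u-p|\le C\ell|x|^\lambda$ in $B_r$ for a polynomial $p$ of degree less than $\lambda$ (with $p=0$ if $\lambda=0$). As $\|v(t)\|_S$ stays bounded when $t\to\infty$, $p$ must vanish. Hence $\|\bar v(t)\|\le C\ell$ for $e^{-t}<r$.
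\end{proof}

\section{The capacity forms and their ordered products}

The infimum in \eqref{gamma} is the squared distance, in the norm $\|\nabla^m\cdot\|_{L^2}$, from $\zeta_j|x|^\lambda P$ to the linear space $C_0^\infty(C_{r_{j+2},r_{j-2}}\setminus K_j)$. So $\gamma_j$ is indeed a nonnegative quadratic form. By \eqref{dir2},
\begin{equation}\label{capE}
\gamma_j(P)\approx\inf\big\{E(U):\ U\in C_0^\infty((t_{j-2},t_{j+2})\times S),\ U=P\text{ near }K_j\big\}.
\end{equation}

The second assertion below is a version of the capacitary Poincar\'e inequality of \cite{MT}, \cite[\S5]{MM1}, in which we do not pass to the infimum over $P$.

\begin{lemma}\label{l:cap}
Let $j\ge1$ and $P\in\Pi$.
\begin{enumerate}
\item[\rm(a)] $\gamma_j(P)\le\Lambda\|P\|^2$, where $\Lambda$ depends only on $m$ and $n$.
\item[\rm(b)] If $v$ is admissible and $t\in I_j$, then $\gamma_j(\bar v(t))\le CE_j(v)$.
\item[\rm(c)] There is $U_j[P]\in W^{m,2}(\RR\times S)$, supported in ${\rm supp}\,\chi_j\times S$, such that $\chi_jP-U_j[P]$ is admissible and $E(U_j[P])\le C\gamma_j(P)$.
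\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $U=\zeta_jP$ in \eqref{capE} and use \eqref{cut}.

Both sides of (b) are continuous in $W^{m,2}(I_j\times S)$, so we may assume $v\in C_0^\infty(\Omega)$. Put $P=\bar v(t)$. Then $U=\zeta_j(P-v)$ is allowed in \eqref{capE}. Since $P-\bar v$ vanishes at $t$, \eqref{cut} gives $E(U)\le CE_j(P-v)=CE_j(v)$.

For (c), take a minimizing sequence $U_\nu$ in \eqref{capE}. It is bounded in $W^{m,2}$ by \eqref{osc}, and a weak limit point $U$ satisfies $E(U)\le C\gamma_j(P)$. Each $\chi_j(P-U_\nu)$ belongs to $C_0^\infty(\Omega)$, so $\chi_j(P-U)$ is admissible. Set $U_j[P]=\chi_jU$ and apply \eqref{cut}, noting that $\bar U(t_{j-2})=0$.
\end{proof}

The rest of this section is linear algebra. It applies to any quadratic forms with $0\le\gamma_j\le\Lambda\|\cdot\|^2$. For $M\ge N\ge0$ put $T_{M,N}=T_MT_N^{-1}$. For a sequence $Y=(Y_j)_{j\ge0}$ in $\Pi$ put
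\[
\cA_j(Y)=\gamma_j(Y_j)+\gamma_j^*(Y_j-Y_{j-1}).
\]
We say that $Y$ has \emph{finite action} if $\sum_{j>N}\cA_j(Y)<\infty$ for some $N$. An \emph{orbit} is a sequence $X_j=T_jP$. It satisfies $X_{j-1}-X_j=Q_jX_j$, and consequently
\begin{equation}\label{orbit}
\begin{gathered}
\|X_{j-1}\|^2-\|X_j\|^2=2\gamma_j(X_j)+\|Q_jX_j\|^2,\\
\|Q_jX_j\|^2\le\Lambda\gamma_j(X_j),\qquad \gamma_j^*(Q_jX_j)\le\gamma_j(X_j).
\end{gathered}
\end{equation}
In particular $\|X_j\|$ is nonincreasing and $\sum_{j\ge1}\cA_j(X)\le2\sum_{j\ge1}\gamma_j(X_j)\le\|P\|^2$. Conversely, a sequence of small action stays close to an orbit.

\begin{lemma}\label{l:disc}
Let $M>N\ge0$ and $A=\sum_{j=N+1}^M\cA_j(Y)<\infty$. Then
\begin{equation}\label{shadow}
\|Y_M-T_{M,N}Y_N\|^2\le2A,\qquad \big(1-\|T_{M,N}\|^2\big)\|Y_N\|^2\le6(2+\Lambda)A .
\end{equation}
\end{lemma}

\begin{proof}
Let $X_j=T_{j,N}Y_N$ and $R_j=Y_j-X_j$. Then $R_N=0$ and
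\[
R_j-R_{j-1}+Q_jR_j=Y_j-Y_{j-1}+Q_jY_j .
\]
Taking the scalar product with $R_j$, we obtain
\[
\tfrac12\big(\|R_j\|^2-\|R_{j-1}\|^2\big)+\gamma_j(R_j)\le\big(2\cA_j(Y)\,\gamma_j(R_j)\big)^{1/2}\le\cA_j(Y)+\tfrac12\gamma_j(R_j).
\]
Summation gives $\|R_M\|^2+\sum\gamma_j(R_j)\le2A$, which contains the first inequality. It also gives $\sum\gamma_j(X_j)\le2\sum\gamma_j(Y_j)+2\sum\gamma_j(R_j)\le6A$. By \eqref{orbit}, $\|Y_N\|^2-\|X_M\|^2\le6(2+\Lambda)A$, and the second inequality follows.
\end{proof}

Consider the space of bounded sequences in $\Pi$ modulo those tending to zero, with the norm $\limsup_j\|Y_j\|$. Let $\cO$ be the subspace formed by the classes of orbits. It is finite-dimensional, hence closed.

\begin{corollary}\label{c:orbits}
Sequences of finite action are bounded, and their classes are exactly the elements of $\cO$. The space $\cO$ does not change when the $\gamma_j$ are replaced by uniformly comparable quadratic forms. Each of the conditions {\rm(ii)} and {\rm(iii)} of Theorem~\ref{t1} is equivalent to $\cO=\{0\}$.
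\end{corollary}

\begin{proof}
Orbits have finite action. If $Y$ has finite action, then by \eqref{shadow} it is bounded, and its class lies within $(2\sum_{j>N}\cA_j(Y))^{1/2}$ of that of the orbit $(T_jT_N^{-1}Y_N)_j$. Letting $N\to\infty$, we see that the class belongs to $\cO$. Comparable forms have comparable duals, and so they have the same sequences of finite action. The last assertion follows from the first and from $\sum_{j\ge1}\cA_j(X)<\infty$ for orbits $X$.
\end{proof}

\section{Sufficient condition for $\lambda$-regularity}

We now attach to each solution a sequence whose action is controlled by the energy. The values $\bar v(t_j)$ are not suitable, since $\gamma_j^*$ may be very large. We replace them by averaged fluxes.

\begin{lemma}\label{l:flux}
For each $u\in\Wo(\Omega)$ there is a sequence $Y=(Y_j)_{j\ge0}$ in $\Pi$ such that
\begin{equation}\label{flux1}
\|Y_j-\bar v(t)\|^2+\|Y_{j-1}-\bar v(t)\|^2\le CE_j(v),\qquad t\in I_j,\quad j\ge1,
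\end{equation}
and, whenever $u$ is polyharmonic in $\Omega\cap B_{r_{j-1}}$,
\begin{equation}\label{flux2}
\cA_j(Y)\le CE_j(v).
\end{equation}
\end{lemma}

\begin{proof}
Let $D=\sigma\partial_t-\partial_t^2$ and define the $\Pi$-valued distribution
\[
w=\sum_{k\in Z}\ \prod_{l:\,\beta_{k,l}\ne0}\Big(1+\frac D{\beta_{k,l}}\Big)v_k .
\]
By \eqref{L} and \eqref{scal}, $\int_SLv\cdot P\,d\omega=\langle Dw,P\rangle$ for $P\in\Pi$. In both parities $\rho Dw=(w-\rho w')'$. Hence, with
\[
Y_j=-\int\theta_j'\,(w-\rho w')\,dt,
\]
we have the identity
\begin{equation}\label{fluxid}
\cB(v,\chi_jP)=\langle Y_j-Y_{j-1},P\rangle,\qquad P\in\Pi .
\end{equation}
Both $w-\bar v$ and $w'$ are linear combinations of $\partial_t^iv_k'$ with $k\in Z$ and $0\le i\le2m-2$. For these $i$ the functions $\partial_t^i\theta_j'$ and $\partial_t^i(\rho\theta_j')$ are bounded by $C$. Integrating by parts, we find
\[
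\Big\|Y_j-\int|\theta_j'|\,\bar v\,dt\Big\|\le C\int_{t_j}^{t_{j+1}}\|\bar v'\|\,dt .
\]
Together with \eqref{osc} this proves \eqref{flux1}.

By \eqref{flux1} and Lemma~\ref{l:cap}(a),(b), $\gamma_j(Y_j)\le CE_j(v)$. If $u$ is polyharmonic in $\Omega\cap B_{r_{j-1}}$, we may test the equation with $\chi_jP-U_j[P]$. Then \eqref{fluxid}, \eqref{loc} and Lemma~\ref{l:cap}(c) give
\[
|\langle Y_j-Y_{j-1},P\rangle|=|\cB(v,U_j[P])|\le CE_j(v)^{1/2}\gamma_j(P)^{1/2}
\]
for all $P$. This means that $\gamma_j^*(Y_j-Y_{j-1})\le CE_j(v)$.
\end{proof}

\begin{proposition}\label{p:asym}
For every $u\in\mathcal H$ there is $P\in\Pi$ with $\bar v(t_j)-T_jP\to0$. For any such $P$, \eqref{asym} and \eqref{limsup} hold, the former in the uniform norm if $n<2m$. In particular, if $T_j\to0$, then $O$ is $\lambda$-regular.
\end{proposition}

\begin{proof}
By Corollary~\ref{c:limsup}, $\sum E_j(v)<\infty$. So the sequence $Y$ of Lemma~\ref{l:flux} has finite action, and $Y_j-\bar v(t_j)\to0$. Corollary~\ref{c:orbits} provides $P$. Now \eqref{asym} follows from \eqref{osc}, and \eqref{limsup} from Corollary~\ref{c:limsup}.
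\end{proof}

The same argument gives a modulus of continuity. For $M\ge1$ let
\[
W_M=\max\sum_{i=1}^l\big(1-\|T_{N_i,N_{i-1}}\|^2\big),
\]
where the maximum is over all $l$ and all integers $0=N_0<N_1<\dots<N_l=M$. Then $W_M\to\infty$ exactly when $T_M\to0$. Indeed, $\|T_M\|^2\le e^{-W_M}$, while $T_M\to0$ implies $T_{M,N}\to0$ for each fixed $N$. The finest partition shows that $W_M\ge c\sum_{j\le M}\min_{\|P\|=1}\gamma_j(P)$, which is the type of exponent appearing in \cite[\S7]{MM1}.

\begin{proposition}\label{p:rate}
If $u\in\Wo(\Omega)$ is polyharmonic in $\Omega\cap B_4$, then
\[
|\nabla^\lambda u(x)|\le Ce^{-cW_M}\|u\|_{L^2(B_4)},\qquad x\in\Omega\cap B_{r_M},\quad M\ge1 .
\]
\end{proposition}

\begin{proof}
Put $\varphi_N=\sum_{j>N}E_j(v)+\sup_{t\ge t_{N-1}}\|\bar v(t)\|^2$ for $N\ge0$. By \eqref{local} and \eqref{flux1}, $\varphi_N\le C(E_{N+1}(v)+\|Y_N\|^2)$. Let $N'>N$ and $\kappa=1-\|T_{N',N}\|^2$. By \eqref{shadow} and \eqref{flux2},
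\[
\kappa\varphi_N\le C\sum_{j=N+1}^{N'}E_j(v)\le C(\varphi_N-\varphi_{N'}).
\]
Thus $\varphi_{N'}\le e^{-c\kappa}\varphi_N$, and iteration gives $\varphi_M\le e^{-cW_M}\varphi_0$. It remains to apply \eqref{start}, \eqref{osc} and \eqref{point}.
\end{proof}

\section{Necessary condition for $\lambda$-regularity}

The necessity of (ii) follows from the fact that every orbit is realized by a solution.

\begin{proposition}\label{p:real}
For every $P\in\Pi$ there is a solution of \eqref{bvp} with $\bar v(t_j)-T_jP\to0$.
\end{proposition}

\begin{proof}
\textbf{Step I: an approximate solution.} Let $X_j=T_jP$, $g_j=\gamma_j(X_j)$ and $\delta_N^2=\sum_{j\ge N}g_j$. By \eqref{orbit}, $\delta_N\to0$. Define the locally finite sums
\[
X=\sum_{j\ge1}\chi_jX_j,\qquad U=\sum_{j\ge1}U_j[X_j],\qquad \phi=X-U .
\]
By Lemma~\ref{l:cap}(c), $\phi$ is admissible, and it vanishes for $t\le t_0$. For $j\ge2$,
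\begin{equation}\label{X}
X=X_j+\theta_{j-1}Q_jX_j\quad\text{on }[t_{j-1},t_j],\qquad\text{so that}\qquad \int_{t_{j-1}}^{t_j}\rho\,e(X)\,dt\le Cg_j
\end{equation}
by \eqref{grid} and \eqref{orbit}. Also $E(U_j[X_j])\le Cg_j$, and \eqref{osc} bounds the $\Pi$-component of $U_j[X_j]$ by $Cg_j^{1/2}$. It follows that
\begin{equation}\label{phi}
E(\phi)+\sup\|\bar\phi\|^2<\infty,\qquad \bar\phi(t_j)-X_j\to0 .
\end{equation}

\smallskip\noindent
\textbf{Step II: estimate of the residual.} Let $N\ge1$. We claim that
\begin{equation}\label{resid}
|\cB(\phi,\psi)|\le C\delta_NE(\psi)^{1/2}
\end{equation}
for every admissible $\psi$ with compact support in $\{t\ge t_N\}$. First, \eqref{loc} gives
\[
|\cB(U,\psi)|\le C\sum_{j\ge N}g_j^{1/2}E_j(\psi)^{1/2}\le C\delta_NE(\psi)^{1/2}.
\]
Next, by \eqref{main} and \eqref{X}, $\cB(X,\psi)$ differs from $\int\langle X',\bar\psi\rangle\,dt$ by at most $C\delta_NE(\psi)^{1/2}$. In this integral $\bar\psi$ is not differentiated, and here we use the admissibility of $\psi$. By Lemma~\ref{l:cap}(b),
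\[
|\langle Q_jX_j,\bar\psi(t)\rangle|\le g_j^{1/2}\gamma_j(\bar\psi(t))^{1/2}\le Cg_j^{1/2}E_j(\psi)^{1/2},\qquad t\in I_j .
\]
Therefore
\[
\Big|\int\langle X',\bar\psi\rangle\,dt\Big|\le\sum_{j>N}\int|\theta_{j-1}'|\,|\langle Q_jX_j,\bar\psi\rangle|\,dt\le C\delta_NE(\psi)^{1/2},
\]
and \eqref{resid} is proved.

\smallskip\noindent
\textbf{Step III: the corrector.} For $M>N$ let $V_M$ be the space of admissible functions supported in $[t_N,t_M]\times S$. It is closed in $W^{m,2}(\RR\times S)$, and $E^{1/2}$ is an equivalent norm on it, with constants depending on $M$. By Lemma~\ref{l:form} and the Lax--Milgram theorem, there is $z_M\in V_M$ such that
\[
\cB(z_M,\psi)=-\cB(\phi,\psi),\qquad\psi\in V_M .
\]
Since $\theta_jz_M\in V_M$, \eqref{resid} and Lemma~\ref{l:glob} give
\[
E(z_M)+\sup\|\bar z_M\|^2\le C\delta_N^2,
\]
with $C$ independent of $M$ and $N$. A subsequence of $(z_M)$ converges weakly in $W^{m,2}_{\rm loc}$ to an admissible function $z$ obeying the same bound.

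Put $v=\phi+z$. Then $\cB(v,\psi)=0$ for all admissible $\psi$ with compact support in $\{t>t_N\}$. By \eqref{phi}, $E(v)+\sup\|\bar v\|^2<\infty$ and
\begin{equation}\label{close}
\limsup_{j\to\infty}\|\bar v(t_j)-X_j\|\le C\delta_N .
\end{equation}
The functions $\theta_jv$ are admissible and have compact support, so they correspond to elements of $\Wo(\Omega)$. These elements are bounded in norm by \eqref{cut} and \eqref{dir1}, and they converge a.e.\ to $u=|x|^\lambda v$. Hence $u\in\Wo(\Omega)$, and therefore $u\in\mathcal H$.

\smallskip\noindent
\textbf{Step IV: passage to smooth data.} For $u\in\mathcal H$ let $Ju$ be the class of the sequence $(\bar v(t_j))$. By Proposition~\ref{p:asym}, $J$ maps $\mathcal H$ linearly into $\cO$. By \eqref{close}, in which $P$ and $N$ are arbitrary, its range is dense.

Let $u\in\mathcal H$ be polyharmonic in $\Omega\cap B_{r_N}$, and regard $F=(-\Delta)^mu$ as an element of the dual of $\Wo(\Omega)$. The space $C_0^\infty(\Omega)$ is dense in this dual, so there are $f_\nu\in C_0^\infty(\Omega)$ with $f_\nu\to F$. The multiplier $\eta(x)=\theta_N(\log|x|^{-1})$ is smooth, vanishes on $B_{r_{N+1}}$, and satisfies $\eta F=F$. Thus $\eta f_\nu\to F$, and the solutions $u_\nu$ of \eqref{bvp} with data $\eta f_\nu$ converge to $u$ in $\Wo(\Omega)$. All the differences $u_\nu-u$ are polyharmonic in $\Omega\cap B_{r_{N+1}}$, so \eqref{local} gives $Ju_\nu\to Ju$.

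Consequently $J$ maps the solutions of \eqref{bvp} onto a dense linear subspace of $\cO$. As $\cO$ is finite-dimensional, this subspace is all of $\cO$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t1} and~\ref{t2}]
Theorem~\ref{t2} is the combination of Propositions~\ref{p:asym} and~\ref{p:real}. It shows that $O$ is $\lambda$-regular if and only if $T_jP\to0$ for every $P\in\Pi$, which is (ii). The remaining assertions of Theorem~\ref{t1} are contained in Corollary~\ref{c:orbits}.
\end{proof}

\section{Examples and comparison with the capacitary series}

We begin by relating $\gamma_j$ to the terms $c_i$ of \eqref{suff} and \eqref{nec}. By rescaling and multiplication by a cut-off, $c_i(P)$ is comparable to $i^{1-\sigma}\inf\|U\|^2_{W^{m,2}(\RR\times S)}$, the infimum being over $U$ equal to $P$ near $\overline{C_{2^{-i},2^{-i+2}}}\setminus\Omega$. For odd $n$ this and \eqref{capE} give $\gamma_j\approx c_{j+1}$. For even $n$, large $j$ and $\|P\|=1$ we have
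\[
c\min\Big\{1,\sum_{2^j\le i<2^{j+1}}\ \inf_{\|R\|=1}c_i(R)\Big\}\le\gamma_j(P)\le C\sum_{2^{j-2}\le i\le2^{j+2}}c_i(P).
\]
The upper bound is obtained by gluing test functions with a partition of unity in $t$. For the lower bound let $U$ be as in \eqref{capE}. If $E(U)$ is below a small constant, then $\|P-\bar U\|\ge1/2$ everywhere, by \eqref{osc}. With $\tau=i\log2$, a cut-off of $U-\bar U(\tau)$ shows that $c_i(P-\bar U(\tau))\le C\int_{\tau-3}^{\tau+3}\rho\,e(U)\,dt$, and we sum over $i$.

Thus, in either parity, \eqref{suff} implies $\sum_j\min_{\|P\|=1}\gamma_j(P)=\infty$, and hence (ii). Condition (iii) for constant sequences implies \eqref{nec}. So Theorem~\ref{t1} contains both conditions of Mayboroda and Maz'ya.

\medskip
For the rest of the section $n<2m$, so that $1\le\lambda\le m-1$. As in \cite[\S9]{MM1}, we remove from a ball a sequence of finite clusters of points. Let $e_1,\dots,e_n$ be the standard basis, and let $F_\alpha$ be the image of $F_0=\{\pm e_2,\dots,\pm e_n\}$ under the rotation through the angle $\alpha$ in the $(x_1,x_2)$-plane. Let
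\[
P_\alpha(\omega)=c_*(\omega_1\cos\alpha+\omega_2\sin\alpha)^\lambda\in\Pi,\qquad\|P_\alpha\|=1 .
\]
The constant $c_*>0$ does not depend on $\alpha$, because \eqref{scal} is rotation invariant. Put $j_k=2k^2$ and $s_k=\frac34r_{j_k}$. Given real numbers $\alpha_1,\alpha_2,\dots$, consider the domain
\begin{equation}\label{dom}
\Omega=B_2\setminus\Big(\{O\}\cup\bigcup_{k\ge1}s_kF_{\alpha_k}\Big).
\end{equation}
Here $K_j=s_kF_{\alpha_k}$ for $j\in\{j_k,j_k+1\}$. For all other $j\ge1$ the set $K_j$ is empty and $\gamma_j=0$. Let $H_k$ be the orthogonal projection of $\Pi$ onto $P_{\alpha_k}^\perp$.

\begin{lemma}\label{l:cluster}
For $j\in\{j_k,j_k+1\}$ we have $\gamma_j(P)\approx\|H_kP\|^2$. If $\overline{C_{2^{-i},2^{-i+2}}}\setminus\Omega=s_kF_{\alpha_k}$, then $c_i(P_{\alpha_k})=0$ and $c_i(P)\ge c\|H_kP\|^2$.
\end{lemma}

\begin{proof}
After a rotation, $\alpha_k=0$. Let $x^0\in s_kF_0$ and $\eta_l(x)=1-\theta_l(\log|x-x^0|^{-1})$. The polynomial $|x|^\lambda P_0=c_*x_1^\lambda$ is homogeneous of degree $\lambda<m$ in $x-x^0$. Hence
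\[
\int|\nabla^m(\eta_lx_1^\lambda)|^2dx\le C\int_{t_l}^{t_{l+1}}\rho^{-2}e^{-\sigma t}dt\le C2^{-l}.
\]
Summing over $x^0$ and letting $l\to\infty$, we get $\gamma_j(P_0)=0$. Multiplying these test functions by $|x|^{-\lambda}$, we get $c_i(P_0)=0$. By Lemma~\ref{l:cap}(a), $\gamma_j(P)=\gamma_j(H_kP)\le\Lambda\|H_kP\|^2$.

For the lower bounds, note that $W^{m,2}$ embeds into $C^{\lambda-1}$. For $U$ as in \eqref{capE}, the squared $W^{m,2}$-norm on a strip of unit length is at most $CE(U)$, by \eqref{osc}. So both $\gamma_j(P)$ and $c_i(P)$ dominate a constant multiple of
\[
\sum_{\omega\in F_0}\ \sum_{l<\lambda}|\nabla_\omega^lP(\omega)|^2 .
\]
It suffices to show that this fixed quadratic form vanishes only on multiples of $P_0$. Every $P\in\Pi$ is the restriction to $S$ of $p+q$, where $p$ and $q$ are homogeneous polynomials of degrees $\lambda$ and $\lambda-1$. Suppose that the form vanishes at $P$. Since $F_0=-F_0$ and $p$, $q$ have opposite parity, it vanishes at $p$ and $q$ separately. By homogeneity, all partial derivatives of $p$ and $q$ of order less than $\lambda$ vanish at $e_2,\dots,e_n$. Taylor's formula gives $q=0$ and $p(x+e_l)=p(x)$ for $l\ge2$. Thus $p$ is a multiple of $x_1^\lambda$.
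\end{proof}

\begin{proposition}\label{p:ex}
For the domain \eqref{dom},
\[
O\text{ is $\lambda$-regular}\quad\Longleftrightarrow\quad\sum_k\sin^2(\alpha_k-\alpha_{k-1})=\infty .
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{t1} and Lemma~\ref{l:cluster}, we may take $Q_j=H_k$ for $j\in\{j_k,j_k+1\}$. Let $d_k$ be the sine of the angle between the lines $\RR P_{\alpha_{k-1}}$ and $\RR P_{\alpha_k}$. The function $1-\langle P_\alpha,P_0\rangle^2$ is smooth and $\pi$-periodic, vanishes only on $\pi\mathbb Z$, and is comparable to $\alpha^2$ near $0$, since $\partial_\alpha P_\alpha\ne0$. Therefore $d_k^2\approx\sin^2(\alpha_k-\alpha_{k-1})$.

Suppose that $\sum d_k^2<\infty$, and choose $k_0$ so that $d_k<1$ for $k>k_0$. Put $R_{k_0}=P_{\alpha_{k_0}}$ and $R_k=R_{k-1}-H_kR_{k-1}$. Then $R_k\in\RR P_{\alpha_k}$, and $\|R_k\|^2=\prod_{l=k_0+1}^k(1-d_l^2)$ has a positive limit. Let $Y_j=R_k$ for $j_k\le j<j_{k+1}$, and $Y_j=0$ for $j<j_{k_0}$. For $k>k_0$ we have $\cA_{j_k}(Y)=\|H_kR_{k-1}\|^2\le d_k^2$, and $\cA_j(Y)=0$ for all other $j>j_{k_0}$. So $Y$ has finite action and does not tend to zero. By Corollary~\ref{c:orbits} and Theorem~\ref{t1}, $O$ is irregular.

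Conversely, let $O$ be irregular. Then there is an orbit with $\inf\|X_j\|>0$. Put $R=X_{j_k-1}$. We have both $R=X_{j_{k-1}+1}$ and $R=(I+H_k)X_{j_k}$. The triangle inequality for the sine of the angle between lines gives
\[
d_k\|R\|\le\|H_{k-1}R\|+\|H_kR\|=\|H_{k-1}X_{j_{k-1}+1}\|+2\|H_kX_{j_k}\| .
\]
The right-hand side is square summable in $k$ by \eqref{orbit}. Hence $\sum d_k^2<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
Let $\Omega'$ be the domain \eqref{dom} with $\alpha_k=k^{-1/2}$. By Proposition~\ref{p:ex}, $O$ is irregular for $\Omega'$. Let $\nu_l\le2l$ be the $l$-th positive integer not divisible by $4$. Define $\Omega''$ by the same angles, taken in the order
\[
\nu_1^{-1/2},\ 4^{-1/2},\ \nu_2^{-1/2},\ 8^{-1/2},\ \nu_3^{-1/2},\ 12^{-1/2},\ \dots
\]
Since $c\,l^{-1/2}\le\nu_l^{-1/2}-(4l)^{-1/2}\le1$, the point $O$ is regular for $\Omega''$.

As $s_{k+1}/s_k\to0$, each annulus $\overline{C_{2^{-i},2^{-i+2}}}$ with large $i$ contains at most one cluster. By Lemma~\ref{l:cluster}, for either domain the series \eqref{suff} has only finitely many nonzero terms. The same lemma shows that \eqref{nec} holds, provided $\sum_k\|H_kP\|^2=\infty$ for each unit vector $P$. This sum does not depend on the order of the angles, so take $\alpha_k=k^{-1/2}$. If $P\ne\pm P_0$, its terms have a positive limit. If $P=\pm P_0$, they are comparable to $1/k$. In both cases the sum diverges.

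Finally, for odd $n$ the definition \eqref{gamma} is invariant under dyadic dilations. So $\gamma_{j_k}$ and $\gamma_{j_k+1}$ depend only on the angle of the $k$-th cluster, and the two sequences of forms are rearrangements of each other.
\end{proof}

\noindent{\it Remark.} The leading term in \eqref{asym} need not converge. Take $\alpha_k=\log k$ in \eqref{dom}. The vectors in the proof of Proposition~\ref{p:ex} are then $R_k=\mu_kP_{\log k}$ with $\mu_k\to\mu\ne0$. By Corollary~\ref{c:orbits} and Theorem~\ref{t2}, some solution of \eqref{bvp} satisfies $s_k^{-\lambda}u(s_k\,\cdot)-P_{\log k}\to0$ uniformly on $S$. Every $P_\alpha$ is thus a limit point of $r^{-\lambda}u(r\,\cdot)$ as $r\to0$.

\begin{thebibliography}{99}

\bibitem{A} B.\,D.\,O. Anderson, \emph{Exponential stability of linear equations arising in adaptive identification}, IEEE Trans. Automat. Control 22 (1977), 83--88.

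\bibitem{Li} H. Li, \emph{Counterexamples for polyharmonic Dirichlet problems and $m$-harmonic capacity}, arXiv:2611.39554 (2026).

\bibitem{MM1} S. Mayboroda, V. Maz'ya, \emph{Boundedness of the gradient of a solution and Wiener test of order one for the biharmonic equation}, Invent. Math. 175 (2009), 287--334.

\bibitem{MM2} S. Mayboroda, V. Maz'ya, \emph{Regularity of solutions to the polyharmonic equation in general domains}, Invent. Math. 196 (2014), 1--68.

\bibitem{MM3} S. Mayboroda, V. Maz'ya, \emph{Polyharmonic capacity and Wiener test of higher order}, Invent. Math. 211 (2018), 779--853; arXiv:1411.4202.

\bibitem{M} V. Maz'ya, \emph{The Wiener test for higher order elliptic equations}, Duke Math. J. 115 (2002), 479--512.

\bibitem{MMc} V. Maz'ya, R. McOwen, \emph{Differentiability of solutions to second-order elliptic equations via dynamical systems}, J. Differential Equations 250 (2011), 1137--1168; arXiv:1004.1618.

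\bibitem{MT} V. Maz'ya, G. Tashchiyan, \emph{On the behavior of the gradient of the solution of the Dirichlet problem for the biharmonic equation near a boundary point of a three-dimensional domain}, Sibirsk. Mat. Zh. 31 (1990), no.~6, 113--126.

\bibitem{MN} A.\,P. Morgan, K.\,S. Narendra, \emph{On the uniform asymptotic stability of certain linear nonautonomous differential equations}, SIAM J. Control Optim. 15 (1977), 5--24.

\bibitem{W} N. Wiener, \emph{The Dirichlet problem}, J. Math. Phys. 3 (1924), 127--146.

\end{thebibliography}

\end{document}
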